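\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\hu}{\hat u}
\newcommand{\hT}{\hat T}
\newcommand{\av}[1]{\langle #1\rangle}

\title{On the Double-Well Fixed Point\\ and\\ Critical Hierarchical Renormalization Group Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The renormalization group (RG) flow of hierarchical scalar field theory is controlled in every dimension $2<d<4$ and for every scale factor $L>1$, with no small parameter and no computer assistance. There is exactly one even double-well fixed point. Apart from the volume term it has one relevant even direction and no marginal one. It attracts, exponentially fast, every critical potential in the Griffiths--Hurst--Sherman class. This class contains the $\Phi^4$-model at any positive coupling and Dyson's hierarchical Ising model. These models have a unique critical point, a common non-Gaussian limit and a common exponent $\nu>1/2$. The proof uses total positivity, two exact sum rules and a Lyapunov function.
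\end{abstract}

\section{Introduction}

Wilson's description of a critical point below four dimensions \cite{WK74} makes three claims. The first is that the RG transformation has a non-Gaussian fixed point with a double-well potential. The second is that this fixed point has only one relevant even direction. The third is universality: after one parameter has been tuned, different models flow to this same fixed point. In hierarchical models \cite{D69} an RG step acts on functions of one real variable, and the claims become precise statements about a nonlinear integral operator.

Pordt \cite[Sect.~4]{P94} treats the fixed point problem by an exact beta-function for finitely many couplings, and proposes this as a route to theories without a small coupling constant. The rigorous results for the scalar model that we know of are of three kinds.

Near four dimensions, Bleher and Sinai constructed the fixed point, computed its leading eigenvalues and proved convergence for families which start close to it (\cite{BS75}, cp.~\cite{CE77,GK83} and the review \cite{B10}). For $d=3$, Koch and Wittwer constructed the fixed point and bounded its critical index with the help of a computer \cite{KW86,KW88,KW91,KW94}. For the differential equation which arises as $L\to1$, Felder constructed fixed points in the whole range of dimensions \cite{F87}. The corresponding construction for the discrete transformation is listed as missing in \cite[Sect.~0.4]{PW94}. At strong coupling, the critical flow of the Ising model has been controlled for $d=4$, where the limit is Gaussian, again with a computer \cite{HHW01}. See \cite{M07} and the introduction of \cite{H22} for surveys.

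The purpose of this paper is to prove all three claims for every $2<d<4$ and every $L>1$, and to prove that the fixed point is unique. To our knowledge, existence is new away from $d=4-\epsilon$ and $d=3$. Global uniqueness, and convergence from arbitrary coupling, are new in those cases as well. We treat the hierarchical problem of \cite{P94}; the polymer estimates given there for the full model are not needed.

Several tools are borrowed. The class of potentials comes from Ellis, Monroe and Newman \cite{EMN76}. Its invariance, together with the Brascamp--Lieb and Cram\'er--Rao inequalities, was recently used for the hierarchical sinh-Gordon model \cite{ABHZ26}. The oscillation theory is that of Gantmacher and Krein \cite{GaK02,K68}. Excluding a zero mode by playing oscillation against identities which come from symmetries is a strategy used for ground states by Frank and Lenzmann \cite{FL13}. Our Lyapunov function is a discrete relative of one known for $L\to1$ \cite{Z94}. The main new step is the combination of the sum rules (\ref{rules}) with a quantity which decreases during one integration step.

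Section 2 defines the transformation and states the results. Section 3 locates the eigenvalues at an arbitrary double-well fixed point. Section 4 gives norm estimates which hold along every flow and describes the limit points. In Sect.~5 these are combined to prove convergence, existence, uniqueness and the scaling law, and the Ising model is treated as an example.

\section{Hierarchical Renormalization Group Transformations}

Fix real numbers $L>1$ and $2<d<4$, and put
\[
p:=L^d,\qquad \beta:=L^{1-d/2}=:e^{-\tau},\qquad \gamma:=1-\beta^2,\qquad B:=p\beta^2=L^2 .
\]
The conditions on $d$ say that $\beta<1$ and $p\beta^4>1$. Let $\mu$ be the standard Gaussian measure on $\R$ and
\[
P_tg(x):=\int g\bigl(e^{-t}x+\sqrt{1-e^{-2t}}\,y\bigr)\,d\mu(y),\qquad P:=P_\tau .
\]
The $P_t$ are positive self-adjoint contractions of $L^2(\mu)$, with generator $A=\partial^2-x\partial$. The transformation of \cite[Sect.~4.2]{P94} is $Z\mapsto[\int d\mu_\gamma(\Phi)\,Z(\Phi+\beta\,\cdot\,)]^{p}$, where $\mu_\gamma$ has variance $\gamma$. Our value of $\gamma$ only fixes the unit of the field. With $Z=u^p$ the transformation becomes
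\[
Tu:=P(u^p).
\]
It has the Gaussian fixed point $1$ and the high-temperature fixed point
\[
u_{HT}=\mathrm{const}\cdot e^{-a_*x^2/2},\qquad a_*:=\frac{B-1}{p\gamma}<\kappa:=\frac{\beta^2}{\gamma}.
\]
A {\em double-well fixed point} is a bounded even solution $u=e^{-V}$ of $Tu=u$ such that $V'$ changes sign exactly three times. We write $\|\cdot\|$ for the supremum norm, and $X$ for the Banach space of even continuous functions which vanish at infinity.

\subsection{Phases and Results}

Define the {\em Griffiths--Hurst--Sherman (GHS) class}
\[
\cG:=\{V\in C^1(\R)\ |\ V\text{ even},\ V'\text{ convex on }[0,\infty),\ V(x)\to\infty\text{ as }x\to\infty\}.
\]
For $V\in\cG$ the quotient $V'(x)/x$ is nondecreasing for $x>0$ and eventually positive, so $e^{-V}$ has Gaussian decay. Put $\hT u:=Tu/Tu(0)$. The {\em flow} of $V$ is $\hu_n=e^{-V_n}:=\hT^ne^{-V}$. We say that $V$ is
\begin{itemize}
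\item in the {\em high-temperature phase} (HT) if $V_n''(0)>0$ for some $n\ge1$,
\item in the {\em low-temperature phase} (LT) if $\min V_n\to-\infty$,
\item {\em critical} otherwise.
\end{itemize}
A {\em monotone family} consists of potentials $V^m\in\cG$ with $V^m(0)=0$, for $m$ in an interval, such that $m\mapsto e^{-V^m}\in X$ is $C^1$ and $\partial_mV^m$ is strictly increasing in $x\ge0$.

\medskip\noindent{\bf Theorem.} {\em Let $L>1$ and $2<d<4$.
\begin{itemize}
\item[(a)] There is exactly one double-well fixed point $u_*$. Its potential lies in $\cG$.
\item[(b)] The linearization $h\mapsto pP(u_*^{p-1}h)$ has simple eigenvalues $\lambda_0>\lambda_1>\dots>0$ in $L^2(u_*^{p-1}\mu)$, with eigenfunctions of alternating parity. They obey $\lambda_0=L^d$, $\lambda_1=L^{d/2+1}$, $\lambda_3=L^{d/2-1}$ and
\[
L^{-2}<\lambda_4<1<\lambda_2<L^2 .
\]
\item[(c)] For every critical $V\in\cG$ and every $\theta>\lambda_4$ we have $\|\hu_n-\hu_*\|=O(\theta^n)$, where $\hu_*:=u_*/u_*(0)$.
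\item[(d)] A monotone family which meets both phases has exactly one critical parameter $m_c$. It is HT for $m>m_c$ and LT for $m<m_c$. This applies to $gx^4+mx^2/2$ for every $g>0$.
\item[(e)] For such a family and $m>m_c$, let $n(m)$ be the first $n\ge1$ with $(V^m_n)''(0)>a_*/2$. As $m\downarrow m_c$, the length at which the flow becomes massive obeys
\[
L^{n(m)}\asymp(m-m_c)^{-\nu},\qquad \nu:=\frac{\ln L}{\ln\lambda_2}\in\Bigl(\frac12,\frac2{d-2}\Bigr).
\]
\end{itemize}}
\noindent Here $\asymp$ means that the ratio stays between two positive constants.

\subsection{Convexity Properties}

We use the following case of the GHS inequality \cite[Theorem 1.2(c)]{EMN76}: if $V\in\cG$, the third derivative of $x\mapsto\ln\int e^{xy-V(y)}dy$ is nonpositive for $x\ge0$. Apply it to $pV$ plus a positive multiple of $y^2$. This gives
\begin{equation}\label{ghs}
V\in\cG\ \Longrightarrow\ U_t:=-\ln P_t(e^{-pV})\in\cG\qquad(t\ge0).
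\end{equation}
For $t>0$ the function $U_t$ is real-analytic. Hence it is quadratic, or else $U_t''$ is strictly increasing on $[0,\infty)$. It obeys $\partial_tU=AU-U'^2$. Differentiation gives
\begin{align}
(\partial_t-A+2U'\partial)\,U''&=-2U''-2U''^2,\label{U2}\\
(\partial_t-A+2U'\partial)\,U'''&=-3U'''-6U''U'''.\label{U3}
\end{align}

Let $E_x$ and $\mathrm{Var}_x$ refer to the probability density proportional to $\exp\{-(y-\beta x)^2/2\gamma-pV(y)\}$. For any bounded $e^{-V}$ we have
\begin{equation}\label{var}
U_\tau''(x)=\kappa-(\beta/\gamma)^2\,\mathrm{Var}_x(y)\le\kappa .
\end{equation}
Let $a\ge0$. If $V''\ge a$, the Brascamp--Lieb inequality \cite{BL76} bounds the variance above by $(\gamma^{-1}+pa)^{-1}$. If $V''\le a$, the Cram\'er--Rao inequality bounds it below by the same number. With $\psi(a):=Ba/(1+p\gamma a)$ this reads
\begin{equation}\label{bl}
V''\ge a\ \Rightarrow\ U_\tau''\ge\psi(a),\qquad V''\le a\ \Rightarrow\ U_\tau''\le\psi(a).
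\end{equation}
For $a>0$ we have
\begin{equation}\label{moeb}
\frac{a_*}{\psi(a)}-1=\frac1B\Bigl(\frac{a_*}{a}-1\Bigr).
\end{equation}
Since $V_n''(0)=\min V_n''$, the inequality $V_n''(0)>0$ persists for all later $n$, and then $\liminf V_n''(0)\ge a_*$. In particular the two phases are disjoint.

If $e^{-V}$ is a bounded fixed point, then $a:=\sup V''$ lies in $[0,\kappa]$ and $a\le\psi(a)$. Therefore
\begin{equation}\label{astar}
V''\le a_* .
\end{equation}

{\em A fixed point with a non-quadratic potential $V\in\cG$ is a double-well fixed point.} Indeed, $V''(0)>0$ would give $V''\equiv a_*$ by (\ref{bl})--(\ref{astar}). If $V''(0)=0$, then $V$ is convex, and integration by parts gives the contradiction $V''(0)=\kappa p\,E_0[yV'(y)]>0$. So $V''(0)<0$, and the convex function $V'$ changes sign exactly once on $(0,\infty)$.

\section{Relevant and Irrelevant Eigenvalues}

In this section $u=e^{-V}$ is any double-well fixed point. We show that $V\in\cG$ and that (b) holds for $u$.

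\subsection{Oscillation of the Eigenfunctions}

The operator $\cL h:=pP(u^{p-1}h)$ on $H:=L^2(u^{p-1}\mu)$ is unitarily equivalent to $p\,u^{(p-1)/2}Pu^{(p-1)/2}$ on $L^2(\mu)$. It is therefore compact, self-adjoint, positive and injective. Let $\lambda_0\ge\lambda_1\ge\dots$ be its eigenvalues and $h_k$ its eigenfunctions, which are real-analytic. They have the following properties.
\begin{itemize}
\item[(i)] The eigenvalues are simple. The function $h_k$ has exactly $k$ sign changes and parity $(-1)^k$.
\item[(ii)] The Wronskian of $h_0,\dots,h_k$ vanishes nowhere.
\item[(iii)] With suitable signs, $\det[h_{2i}(x_j)]_{i,j=0}^k>0$ for all $k$ and all $0<x_0<\dots<x_k$.
\end{itemize}
We recall the classical argument \cite{GaK02,K68}, since our interval is not compact. It uses the composition formula
\begin{equation}\label{comp}
\det\Bigl[\int f_ig_j\,dm\Bigr]_{i,j=0}^k=\int_{y_0<\dots<y_k}\det[f_i(y_l)]\,\det[g_j(y_l)]\,\prod_l dm(y_l).
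\end{equation}
Up to positive factors depending on $x$ or on $y$ alone, the kernel of $P_t$ is $e^{cxy}$ with $c>0$. It is strictly totally positive: $\det[e^{cx_iy_j}]>0$ for increasing sequences $(x_i)$ and $(y_j)$. So the $(k+1)$th exterior power of $\cL$ has a strictly positive kernel on $\{x_0<\dots<x_k\}$. By the Perron--Jentzsch theorem its top eigenvalue $\lambda_0\cdots\lambda_k$ is simple, and its eigenfunction $\det[h_i(x_j)]$ has a strict sign.

It follows that $\lambda_k>\lambda_{k+1}$ and that $h_k$ has at most $k$ zeros. If $h_k$ had only $j<k$ sign changes, a determinant would supply a combination of $h_0,\dots,h_j$ with exactly these sign changes. This contradicts orthogonality and proves (i).

For (ii), insert $h_i=\lambda_i^{-1}\cL h_i$ into the Wronskian and use (\ref{comp}). The integrand is a positive function times a Vandermonde determinant times $\det[h_i(y_l)]$.

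For (iii), restrict $\cL$ to even functions. On $(0,\infty)$ the kernel becomes $\cosh(cxy)=\sum_n(cxy)^{2n}/(2n)!$. It is strictly totally positive, by (\ref{comp}) for sums and the positivity of generalized Vandermonde determinants. The same argument then applies.

\subsection{Shape of the Potential}

Three eigenfunctions are explicit. They are the familiar volume, magnetic and field-shift perturbations. From $\partial P=\beta P\partial$ and $P(xg)=\beta xPg+(\gamma/\beta)(Pg)'$ we get
\[
\cL u=pu,\qquad \cL(a_*xu+u')=p\beta\,(a_*xu+u'),\qquad \cL u'=\beta^{-1}u' .
\]
The function $a_*x-V'$ is odd, not identically zero, and nondecreasing by (\ref{astar}). So these three functions have $0$, $1$ and $3$ sign changes. By (i) they are multiples of $h_0$, $h_1$ and $h_3$. This gives the stated values of $\lambda_0,\lambda_1,\lambda_3$.

We claim that
\begin{equation}\label{third}
V'''(x)>0\qquad\text{for }x>0 .
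\end{equation}
Divide the $h_k$ by $u$ and apply (ii) to the functions $1$, $a_*x-V'$, $h_2/u$, $V'$. For $k=1$ we find that $a_*-V''$ has no zero. Put
\[
F:=\frac{(h_2/u)'}{a_*-V''},\qquad G:=\frac{V''}{a_*-V''}.
\]
The Wronskians for $k=2$ and $k=3$ are $(a_*-V'')^2F'$ and $(a_*-V'')^3F'^2(G'/F')'$. Hence $G'/F'$ is strictly monotone. It vanishes at $0$ because $G$ is even. So $G'=a_*V'''/(a_*-V'')^2$ has no positive zero.

Now $V'$ vanishes at $0$ and at a positive point. If it were strictly concave on $[0,\infty)$, it would tend to $-\infty$ and $u$ would be unbounded. This proves (\ref{third}). It also follows that $V'\to+\infty$, so $V\in\cG$ and $u\in X$.

{\em On $X$ the operator $\cL$ is compact, and its nonzero spectrum consists of the algebraically simple eigenvalues $\lambda_0,\lambda_2,\lambda_4,\dots$.} The image of the unit ball is equicontinuous and dominated by $pP(u^{p-1})\in X$, which gives compactness. Generalized eigenvectors in $X$ lie in $H$, where $\cL$ is self-adjoint with simple eigenvalues. Conversely, for even $k$ the range of $\lambda_k-\cL$ on $X$ is orthogonal to $h_k$, so it is not all of $X$. The Fredholm alternative gives $h_k\in X$.

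\subsection{Integration Step}

Let $U_t=-\ln P_t(u^p)$ for $0\le t\le\tau$, so that $U_0=pV$ and $U_\tau=V$. No $U_t$ is quadratic, since otherwise $U_\tau$ would be. By (\ref{ghs}) and (\ref{third}), each $U_t''$ is strictly increasing on $[0,\infty)$.

All $x$-derivatives of $U_t$ are polynomially bounded, uniformly in $t$. To see this, note that $V''\le\kappa$ and Jensen's inequality give $P_t(u^p)\ge e^{-C(1+x^2)}$. Consider the probability measure proportional to $u^p(e^{-t}x+\sqrt{1-e^{-2t}}y)\,d\mu(y)$. Under it $e^{y^2/4}$ has mean at most $e^{C'(1+x^2)}$, so all moments of $y$ are polynomially bounded in $x$. For $t=\tau$ we let the derivatives act on the Gaussian kernel and obtain the bounds for $V$. For general $t$ we then let them act on $u^p$. These bounds justify the differentiations and integrations by parts below.

For $k=0,2,4$, with the signs of (iii), define
\[
\av F_{k,t}:=\int F\cdot P_t(u^p)\cdot P_{\tau-t}(u^{p-1}h_k)\,d\mu,\qquad
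\av F_k:=\av F_{k,\tau}=\int F\,u^ph_k\,d\mu .
\]
The eigenvalue equation and the orthogonality of $h_2,h_4$ to $u$ give
\begin{equation}\label{ends}
\av F_{k,0}=\frac{\lambda_k}{p}\av F_k,\qquad \av1_{0,t}>0,\qquad \av1_{2,t}=\av1_{4,t}=0 .
\end{equation}

Let $F$ and $G$ be even and polynomially bounded. Suppose that on $(0,\infty)$ the function $F$ is strictly increasing and $G$ is a strictly convex function of $F$. Then
\begin{equation}\label{cheb}
\av F_{2,t}>0,\qquad \av F_{2,t}\av G_{4,t}-\av G_{2,t}\av F_{4,t}>0 .
\end{equation}
For the proof, note that by (\ref{comp}) the functions $P_{\tau-t}(u^{p-1}h_{2i})$ inherit property (iii). The systems $(1,F)$ and $(1,F,G)$ also have positive determinants at increasing positive points. Apply (\ref{comp}) once more and use (\ref{ends}).

The decisive inequality is
\begin{equation}\label{key}
\av{V''}_4<0 .
\end{equation}
To prove it, put $\alpha_k(t):=\av{U_t''}_{k,t}$ and $\omega_k(t):=\av{U_t''^2}_{k,t}$. Since $A$ is symmetric,
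\[
\frac d{dt}\av{F_t}_{k,t}=\av{(\partial_t-A+2U_t'\partial)F_t}_{k,t}.
\]
So (\ref{U2}) gives $\dot\alpha_k=-2\alpha_k-2\omega_k$. By (\ref{cheb}) with $F=U_t''$ and $G=F^2$, we have $\alpha_2>0$ and
\[
\frac d{dt}\,\frac{\alpha_4}{\alpha_2}=-2\,\frac{\alpha_2\omega_4-\omega_2\alpha_4}{\alpha_2^2}<0 .
\]
By (\ref{ends}), $\alpha_k(0)=\lambda_k\alpha_k(\tau)$. Therefore
\[
\frac{\alpha_4(\tau)}{\alpha_2(\tau)}<\frac{\lambda_4}{\lambda_2}\,\frac{\alpha_4(\tau)}{\alpha_2(\tau)} .
\]
As $\lambda_4<\lambda_2$, this forces $\alpha_4(\tau)<0$, which is (\ref{key}).

\subsection{Sum Rules}

For $k=2,4$ put $s_k:=\av{x^2}_k$, $\rho_k:=\av{xV'}_k$ and $\alpha_k:=\av{V''}_k$. Omitting the index $k$, we have
\begin{equation}\label{rules}
(B-\lambda)\,s=p\gamma(1+\lambda)\,\rho,\qquad
(\lambda-1)(B\lambda-1)\,\rho=(p-1)\gamma\lambda\,\alpha .
\end{equation}
These are derived as follows. The relation $DP=cPD$ holds for the three pairs $(D,c)=(\partial^2,\beta^2)$, $(A,1)$ and $((x-\partial)^2,\beta^{-2})$. Apply $D$ to $u=P(u^p)$ and integrate against $u^{p-1}h_k\,d\mu$. The result is $\av{Du/u}=c(\lambda/p)\av{D(u^p)/u^p}$. With $Q_1:=\av{V'^2-V''}$ and $Q:=\av{pV'^2-V''}$, and with $\av1=0$, the three cases read
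\[
Q_1=\beta^2\lambda Q,\qquad Q_1+\rho=\lambda(Q+\rho),\qquad
Q_1+2\rho+s=\beta^{-2}\lambda\,(Q+2\rho+s/p).
\]
Since $Q=pQ_1+(p-1)\alpha$, the first equation gives $(1-B\lambda)Q=(p-1)\alpha$. The second gives $(1-\lambda)\rho=\gamma\lambda Q$. Together they yield the second sum rule. The third equation, multiplied by $\beta^2$, becomes
\[
(\beta^2-\lambda/p)\,s=2(\lambda-\beta^2)\rho+(1+\beta^2)\gamma\lambda Q=\gamma(1+\lambda)\rho .
\]
This is the first sum rule.

We can now locate $\lambda_2$ and $\lambda_4$. The first sum rule says
\[
\rho_k=\ell(\lambda_k)\,s_k,\qquad \ell(\lambda):=\frac{B-\lambda}{p\gamma(1+\lambda)} .
\]
The function $\ell$ is strictly decreasing for $\lambda>0$, with $\ell(1/B)=a_*$ and $\ell(B)=0$.

The functions $x^2$, $V''$ and $x(a_*x-V')$ are strictly increasing for $x>0$. By (\ref{cheb}) we get $s_2>0$, $\alpha_2>0$ and $\rho_2<a_*s_2$. The last inequality means $B\lambda_2>1$. The second sum rule then gives $(\lambda_2-1)\,\ell(\lambda_2)>0$. Hence $1<\lambda_2<B$.

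The function $xV'$ is strictly convex in $x^2$, because its derivative with respect to $x^2$ is $(V'/x+V'')/2$. By (\ref{cheb}),
\[
0<s_2\rho_4-\rho_2s_4=s_2s_4\,\bigl(\ell(\lambda_4)-\ell(\lambda_2)\bigr).
\]
So $s_4>0$, and $\rho_4>0$ because $\lambda_4<B$. The second sum rule and (\ref{key}) now give $(\lambda_4-1)(B\lambda_4-1)<0$. Hence $1/B<\lambda_4<1$. Thus (b) holds for every double-well fixed point.

\section{Norm Estimates and Limit Points}

In this section $V\in\cG$ is arbitrary and $u=e^{-V}$. Continuity and openness refer to the norm $\|u\|$.

\subsection{Normalization}

Define $M>1$ by $M^{p-1}=\sqrt{1+B}$. If $V''\le\kappa$, then
\[
M^{1-p}\|u\|^p\le\|Tu\|\le\|u\|^p .
\]
For the lower bound, let $x_0$ be a maximum point of $u$. Then $u(x)\ge\|u\|e^{-\kappa(x-x_0)^2/2}$, and we evaluate $Tu$ at $x_0/\beta$.

By (\ref{var}) these bounds apply to $T^nu$ for all $n\ge1$. So $f_n:=p^{-n}\ln\|T^nu\|$ converges to a limit $f$, with $0\le f_n-f\le p^{-n}\ln M$. The convergence is uniform in $u$, so $f$ is continuous. The orbit $u_n:=T^n(e^{-f}u)$ consists of multiples of the $\hu_n$ and obeys
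\begin{equation}\label{norm}
1\le\|u_n\|\le M\qquad(n\ge1).
\end{equation}
If $V''\le\kappa$, this also holds for $n=0$.

\subsection{Lyapunov Function}

Let $(\cdot,\cdot)$ be the scalar product of $L^2(\mu)$. Put $Z_n:=u_n^p$ and
\[
\mathcal E_n:=\frac p{p+1}\int Z_n^{1+1/p}\,d\mu-\frac12(Z_n,PZ_n).
\]
The first term is convex in $Z$, and its gradient at $Z_{n+1}$ is $u_{n+1}=PZ_n$. With $Y:=Z_n-Z_{n+1}$ and $P\ge P^2$ we obtain
\begin{align*}
\mathcal E_n-\mathcal E_{n+1}&\ge(PZ_n,Y)-\tfrac12(Z_n,PZ_n)+\tfrac12(Z_{n+1},PZ_{n+1})\\
&=\tfrac12(Y,PY)\ \ge\ \tfrac12\|u_{n+1}-u_{n+2}\|^2_{L^2(\mu)} .
\end{align*}
By (\ref{norm}) the $\mathcal E_n$ are bounded. Hence $u_{n+1}-u_n\to0$ in $L^2(\mu)$.

For $n\ge2$ each derivative of $u_n$ is bounded uniformly in $n$. So the orbit is precompact for locally uniform convergence of all derivatives, and on its closure this topology agrees with that of $L^2(\mu)$. It follows that {\em the set $\Omega$ of limit points is nonempty, compact and connected, and consists of bounded fixed points.}

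A nonzero element of $\Omega$ is positive. Its potential is even and bounded below, and has a convex derivative on $[0,\infty)$. If this derivative is positive somewhere, the potential lies in $\cG$. Otherwise the derivative is nonpositive and convex, hence nonincreasing, and the lower bound forces it to vanish. By Sect.~2.2, every element of $\Omega$ is therefore $0$, $1$, $u_{HT}$ or a double-well fixed point.

\subsection{Stability of the Phases}

The phase HT is open, because $V_n''(0)$ depends continuously on $u$. If $u_{HT}\in\Omega$, then $V$ is HT.

For LT define $\delta$ by $\delta^{p-1}=1/2$. Choose $r_0$ with $M^p\mu(\sqrt\gamma\,|y|>r_0)\le\delta/2$. Since $\beta<1$, there is $R$ with $R-r_0\ge\beta(R+1)$. Suppose that $u_n\le\delta$ on $[-r,r]$, with $r\ge R$. Then $u_{n+1}\le\delta^p+\delta/2=\delta$ on $[-r-1,r+1]$. By iteration every $v\in\Omega$ has $\|v\|\le\delta<1$. As $\|v\|\le\|v\|^p$, we get $\Omega=\{0\}$.

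By (\ref{norm}), LT means $u_n(0)\to0$, that is, $\Omega=\{0\}$. So $V$ is LT if and only if $\max_{|x|\le R}u_n(x)<\delta$ for some $n\ge1$. Hence LT is open, and $0\in\Omega$ implies LT. A sufficient condition for LT is
\begin{equation}\label{lt}
\max_{|x|\le R}\hu_n(x)<\frac\delta M\,\|\hu_n\|
\end{equation}
for $n=1$, or for $n=0$ if $V''\le\kappa$.

\subsection{Instability of the Gaussian Fixed Point}

{\em If $V$ is critical, then $\Omega\ne\{1\}$.} This is where $d<4$ is used.

Choose $0<\epsilon\le1/8$ with $p\beta^{4+9\epsilon}>1$. Put $r:=\epsilon^{-1/2}$ and $q(x):=x-\epsilon x^3$. On $[0,r]$ we have $q\ge0$, $|q'|\le2$ and
\[
Aq=-(1+6\epsilon)q+\epsilon(2-6\epsilon)x^3 .
\]
Let $I_n:=\int_0^rV_n'''q\,d\mu$. A quadratic potential in $\cG$ is HT, so no $V_n$ is quadratic. Therefore $I_n>0$ for $n\ge1$.

Suppose that $u_n\to1$. Then $I_n\to0$. The first two derivatives of $u_n^p$ are bounded uniformly in $n\ge2$; for $p<2$ use $u_n'^2\le2u_n\|u_n''\|$. Thus, for large $n$, the function $U_t=-\ln P_t(u_n^p)$ obeys $|U_t''|\le\epsilon^2$ and $|U_t'|\le\epsilon^2x$ on $[0,r]$, for all $0\le t\le\tau$.

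Put $I(t):=\int_0^rU_t'''q\,d\mu$. Use (\ref{U3}) and integrate by parts. The only boundary term is a positive multiple of $U_t'''(r)\ge0$. Hence
\[
\dot I\ge\int_0^rU'''\,\bigl[Aq-3q-4U''q+2U'q'-2xU'q\bigr]\,d\mu .
\]
Since $x=q+\epsilon x^3$ and $x^2\le1/\epsilon$, the bracket is at least
\[
-(4+8\epsilon+8\epsilon^2)\,q+\epsilon(2-6\epsilon-4\epsilon^2)\,x^3\ \ge\ -(4+9\epsilon)\,q .
\]
As $U'''\ge0$, we get $\dot I\ge-(4+9\epsilon)I$. But $I(0)=pI_n$ and $I(\tau)=I_{n+1}$. So $I_{n+1}\ge p\beta^{4+9\epsilon}I_n>I_n$ for all large $n$. This contradicts $I_n\to0$.

\section{Critical Flows, Uniqueness, Scaling}

\subsection{Convergence}

Extend $T$ to $X$ by $Tu=P(|u|^p)$. It is $C^1$, and its derivative is locally H\"older continuous with exponent $\zeta:=\min(1,p-1)$. At a double-well fixed point, $1$ is not in the spectrum of the derivative, by Sect.~3. So each double-well fixed point is isolated among the fixed points in $X$. Since $X$ is separable, there are at most countably many.

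Suppose that potentials in $\cG$ converge locally in $C^1$ to a potential in $\cG$. The monotonicity of $V'(x)/x$ gives a common bound $V'(x)\ge cx$, $c>0$, for large $x$ and all but finitely many of them. So the functions $e^{-V}$ converge in $X$.

Let $V$ be critical. By Sect.~4, $\Omega$ contains a double-well fixed point $u_*$. By the last two paragraphs it is isolated in $\Omega$. Since $\Omega$ is connected, $\Omega=\{u_*\}$, and $\hu_n\to\hu_*$ in $X$.

The map $\hT$ acts near $\hu_*$ on the affine space $\{u\in X\,|\,u(0)=1\}$, with tangent space $X_0:=\{h\in X\,|\,h(0)=0\}$. Its derivative $K$ at $\hu_*$ is conjugate to $\cL$ on $X/\R u_*$. So $K$ has the simple eigenvalue $\lambda_2>1$, and the rest of its spectrum lies in $[0,\lambda_4]$.

We use the stable manifold theorem for hyperbolic fixed points of $C^1$ maps of Banach spaces, which does not require invertibility \cite{R89}. It provides a $C^1$ hypersurface $W=W(u_*)$ through $\hu_*$, with $\hT W\subset W$ and the following properties.
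\begin{itemize}
\item Orbits in $W$ converge to $\hu_*$ like $O(\theta^n)$, for every $\theta>\lambda_4$.
\item Every orbit which converges to $\hu_*$ eventually lies in $W$.
\item A vector $h\in X_0$ is tangent to $W$ at $u$ if and only if $D\hT^n(u)h\to0$.
\end{itemize}
This proves (c), except that the limit might still depend on $V$.

\subsection{Transversality}

For positive $u=e^{-V}$ and even $\xi$ we have
\begin{equation}\label{lin}
D\hT(u)(u\xi)=p\,\hT u\cdot\bigl(\cM\xi-\cM\xi(0)\bigr),\qquad \cM\xi(x):=E_x[\xi(y)].
\end{equation}
The law of $|y|$ under $E_x$ depends on $x$ through the weight $\cosh(\beta xy/\gamma)$. For $x'>x\ge0$ the ratio of these weights is strictly increasing in $|y|$. So $\cM$ preserves monotonicity on $[0,\infty)$, and also strict monotonicity.

Let $V^m$ be a monotone family. By (\ref{lin}), each $\partial_mV_n^m$ vanishes at $0$ and is strictly increasing in $x\ge0$. Hence $V_n^m(x)$ and $(V_n^m)''(0)$ are nondecreasing in $m$. So HT persists when $m$ increases, LT persists when $m$ decreases, and the critical parameters form an interval.

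{\em If $u:=\hu_N^m$ lies in $W$, then $\partial_m\hu_N^m$ is not tangent to $W$.} Write this vector as $-u\xi$, with $\xi=\partial_mV_N^m$, and suppose that it is tangent. Let $F$ have Lipschitz constant $C$ and $F(0)=0$. The functions $C\xi\pm F(\xi)$ vanish at $0$ and are nondecreasing on $[0,\infty)$. By (\ref{lin}) we have, pointwise,
\[
\bigl|D\hT^n(u)(uF(\xi))\bigr|\le C\,D\hT^n(u)(u\xi).
\]
The right hand side tends to $0$ in $X$, so $uF(\xi)$ is tangent too. Since $\xi$ is continuous and strictly increasing, the functions $uF(\xi)$ are dense in $X_0$. But the tangent space is a closed hyperplane. This is a contradiction.

For fixed $N$ and $u_*$, the set $\{m\,|\,\hu_N^m\in W(u_*)\}$ is therefore discrete. By Sect.~5.1, countably many such sets cover the critical interval. So this interval is countable, and {\em a monotone family has at most one critical parameter.} Larger parameters are HT and smaller ones are LT. If the family meets both phases, a critical parameter exists, because the phases are open and disjoint. This proves the general part of (d).

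\subsection{Mass Renormalization, Existence and Uniqueness}

Let $V\in\cG$ be non-quadratic with $V(0)=0$, and put $a:=\lim_{x\to\infty}V'(x)/x\in(0,\infty]$. Then $V^m:=V+mx^2/2$, $m>-a$, is a monotone family. {\em It meets both phases.}

As $m\to\infty$ we have $\mathrm{Var}_0(y)\to0$, so $V^m$ is HT by (\ref{var}).

Suppose that $a=\infty$ and let $m\to-\infty$. Then $|y|\to\infty$ in probability under $E_0$. From $\hu_1(x)=e^{-\kappa x^2/2}E_0[\cosh(\beta xy/\gamma)]$ we get $\hu_1(R+1)/\max_{|x|\le R}\hu_1(x)\to\infty$. So (\ref{lt}) holds.

Suppose that $a<\infty$ and put $w:=ax^2/2-V=o(x^2)$. On $[0,\infty)$ the function $w'$ is concave, nonnegative and not identically zero. It is therefore nondecreasing, and $w\to\infty$. As $m\downarrow-a$, the function $Te^{-V^m}$ increases to $P(e^{pw})$, which is locally bounded but not bounded. Again (\ref{lt}) holds.

So there is a unique critical mass. The case $V=gx^4$ completes the proof of (d). By Sect.~5.1 its critical flow converges to a double-well fixed point. This proves existence.

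For uniqueness, let $V_{(0)}$ and $V_{(1)}$ be the potentials of two double-well fixed points, shifted so that they vanish at $0$. For $\sigma\in[0,1]$, the potential $V_{(\sigma)}:=(1-\sigma)V_{(0)}+\sigma V_{(1)}$ lies in $\cG$ and is non-quadratic by (\ref{third}). Let $m(\sigma)$ be its critical mass, and let $u_{(\sigma)}$ be the fixed point to which the critical flow converges. We have $m(0)=m(1)=0$, so $u_{(0)}$ and $u_{(1)}$ are the given fixed points.

Fix $\sigma_0$. For large $N$ the curve $m\mapsto\hT^N\exp\{-V_{(\sigma_0)}-mx^2/2\}$ crosses $W(u_{(\sigma_0)})$ transversally at $m(\sigma_0)$. By continuity and the intermediate value theorem, the corresponding curve for $\sigma$ near $\sigma_0$ also meets $W(u_{(\sigma_0)})$. At that value of $m$ the flow converges to $\hu_{(\sigma_0)}$. It is therefore critical, so $m=m(\sigma)$ and $u_{(\sigma)}=u_{(\sigma_0)}$.

Thus $\sigma\mapsto u_{(\sigma)}$ is locally constant, and $u_{(0)}=u_{(1)}$. This completes the proof of (a), (b) and (c).

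\subsection{The Critical Exponent}

We prove (e). Write $\hu_*=e^{-V_*}$ and fix $\theta\in(\lambda_4,1)$. Split $z\in X_0$ into its relevant part $z^+$ and its irrelevant part $z^-$, according to the spectrum of $K$. Choose an equivalent norm $|z|=\max(|z^+|,|z^-|)$ in which $K$ strictly contracts the irrelevant part.

Operators close to $K$ preserve the open cone $\{|z^-|<|z^+|\}$ and expand its vectors by a fixed factor greater than $1$. A vector which never enters the cone under a sequence of such operators tends to $0$. By Sect.~5.2, the vector $\partial_m\hu_N^m$ at $m_c$ therefore lies in the cone for all large $N$.

Fix a small $\epsilon>0$ and then a large $N$. Put $z_n:=\hu_n^m-\hu_n^{m_c}$. For $m>m_c$ close to $m_c$, the vector $z_N$ lies in the cone and $|z_N|\asymp m-m_c$. Let $n_1$ be the first $n\ge N$ with $|z_n|\ge\epsilon$. For $N\le n<n_1$ we have
\[
|z_{n+1}-Kz_n|\le C\,(|z_n|+\theta^n)^\zeta\,|z_n| .
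\]
So $z_n$ stays in the cone, grows geometrically, and obeys
\[
|z_{n+1}|=\lambda_2|z_n|\,\bigl(1+O((|z_n|+\theta^n)^\zeta)\bigr).
\]
The errors are summable, uniformly in $m$. Hence
\begin{equation}\label{exit}
\lambda_2^{n_1}(m-m_c)\asymp1 .
\end{equation}
Since $\hu^m_{n_1-1}$ is close to $\hu_*$ and $V_*''(0)<0$, we have $(V^m_{n_1})''(0)<0$. So $n(m)>n_1$.

It remains to bound $n(m)-n_1$. Take any sequence $m\downarrow m_c$. The functions $\hu^m_{n_1-1}$ have uniformly bounded derivatives. They are dominated by $\hu^{m_c}_{n_1-1}$, which converges in $X$. So a subsequence converges in $X$, and along it $\hu^m_{n_1}\to e^{-\tilde V}$, with a real-analytic $\tilde V\in\cG$ and $\tilde V''\le\kappa$.

The difference $\tilde V-V_*$ is nondecreasing on $[0,\infty)$ by Sect.~5.2. It is not zero, because $|z_{n_1}|\ge\epsilon$. By analyticity it is strictly increasing. So the segment from $V_*$ to $\tilde V$ is a monotone family whose left end is critical, and $\tilde V$ is HT.

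Hence $\tilde V_k''(0)>a_*/2$ for some $k\ge1$, and eventually $n(m)\le n_1+k$ along the subsequence. The sequence was arbitrary, so $n(m)-n_1$ stays bounded as $m\downarrow m_c$. With (\ref{exit}) this gives the scaling law. The bounds on $\nu$ follow from $\lambda_3<\lambda_2<L^2$. The Theorem is proven.

\subsection{Example: Dyson's Ising Model}

Let $p\ge2$ be an integer. Place spins $\pm1$ on $\{1,\dots,p^n\}$, and divide this set into consecutive $k$-blocks $\Delta$ of length $p^k$. Let $S_\Delta$ be the total spin in $\Delta$, and $S$ the sum of all spins. For $J>0$ let $\mathbb E_n$ be the expectation with weight
\[
\exp\Bigl\{\frac{\gamma J^2}{2B}\sum_{k=1}^nb^{2(k-1)}\sum_{k\text{-blocks }\Delta}S_\Delta^2\Bigr\},\qquad b:=L^{-1-d/2}.
\]
For $p=2$ this is Dyson's model, with inverse temperature proportional to $J^2$. Its decay exponent $1+2/d$ runs through the whole non-classical interval $(3/2,2)$.

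Completing the square gives $T(u_{HT}\,g)(x)=u_{HT}(x)\int g(bx+\sqrt{\gamma/B}\,y)^p\,d\mu(y)$. By induction, the flow of
\[
V(x)=\tfrac12a_*x^2-\ln\cosh Jx
\]
is $\hu_n(x)=e^{-a_*x^2/2}\,\mathbb E_n[e^{Jb^nxS}]$. These potentials form a monotone family with parameter $m=-J$. They are HT for $J^2<a_*$, by (\ref{bl}). For large $J$ they obey (\ref{lt}) with $n=0$, since $e^{-V}\le e^{JR}$ on $[-R,R]$ and $\|e^{-V}\|\ge\frac12e^{J^2/2a_*}$.

So there is a unique critical $J_c$. By (c), at $J_c$ the Laplace transforms of $J_cb^nS$ converge to $\exp\{a_*x^2/2-V_*(x)\}$. {\em Hence $L^{-n(d+2)/2}S$ converges in distribution, with all moments, to a non-Gaussian law.}

The susceptibility in finite volume is
\[
\chi_n:=p^{-n}\,\mathbb E_n[S^2]=J^{-2}B^n\bigl(a_*-V_n''(0)\bigr).
\]
It is nondecreasing in $n$, because the last level of the interaction weights $p$ independent blocks by an increasing function of $S^2$. Let $J<J_c$ be close to $J_c$, and put $\chi:=\lim\chi_n$. Taking $n=n(m)-1$ gives $\chi\ge\frac12a_*J^{-2}B^{n(m)-1}$. For $n\ge n(m)$, (\ref{bl}) and (\ref{moeb}) give $a_*-V_n''(0)\le a_*B^{n(m)-n}$, so $\chi\le a_*J^{-2}B^{n(m)}$. By (e),
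\[
\chi\asymp(J_c-J)^{-2\nu}\qquad(J\uparrow J_c),\qquad 2\nu>1 .
\]

\section{Conclusion}

For $2<d<4$ a hierarchical RG flow in the GHS class does one of three things. The potential becomes convex, or its two wells become infinitely deep, or it converges to the unique double-well fixed point. Along a monotone family the third case occurs for at most one parameter. The exponent $\nu$ depends only on $d$ and $L$, and it never takes the mean-field value $1/2$.

No truncation to finitely many couplings is needed. Large fields are controlled by the convexity of $V'$ and by the normalization (\ref{norm}). The split into relevant and irrelevant directions follows from the inequality (\ref{key}) and the sum rules (\ref{rules}).

Three questions are not answered here. We obtain bounds on the exponents, but not their values. Fixed points with three or more wells lie outside $\cG$ and are not constructed. Finally, total positivity relies on the field being a single real variable, so the argument does not extend as it stands to the polymer flows of the full lattice model.

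\end{document}
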